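\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ave}{ave}
\DeclareMathOperator{\iso}{iso}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\loss}{\mathcal{L}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\err}{\mathrm{err}_\star}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\title{Approximation guarantees for the monotone single index model under general designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

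\begin{abstract}
We consider the monotone single index model when the model may be wrong and the design has no particular shape. Polynomial-time methods whose squared error is within a small factor of the best possible error $\OPT$ have so far relied on Gaussian, log-concave or similarly regular covariates. We show that two crude conditions are enough: linear forms have light tails, and high-dimensional projections do not concentrate near a point. For subgaussian designs of this kind we compute a monotone single index fit with error $O(\OPT\log(1/\OPT))+\eps$. The class contains the Boolean cube, mixtures of any number of well-conditioned Gaussians with bounded means, and all subgaussian designs perturbed by Gaussian noise. Reweighting the design by an arbitrary density bounded by $\Lambda$ adds only $O(\log\Lambda)$ to the approximation factor. For a sparse index and a Lipschitz link, the sample size is polylogarithmic in the dimension $p$. With no assumption at all on the design, the factor is $O(p)$. Finally, if the responses follow the model with random noise and a fraction $\eta$ of them is corrupted, we estimate the regression function with squared error $\eta$ up to logarithmic factors, however steep the link.
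\end{abstract}

\section{Introduction}
In the monotone single index model, a response $Y\in[0,1]$ depends on a covariate vector $X\in\R^p$ through
\begin{equation}\label{eq:model}
\E[Y\mid X]=g_\star(X^\top u_\star),
\end{equation}
where the index $u_\star$ and the nondecreasing link $g_\star$ are both unknown. Dai, Song, Barber and Raskutti \cite{DSBR} showed that a sparse index can be estimated efficiently even when the distribution of $X$ is neither known nor symmetric. Their theory assumes that \eqref{eq:model} holds exactly.

In this paper we ask what can be done when neither the design nor the model is under our control. The natural benchmark is then the least squares fit,
\[
\OPT=\inf_{g,u}\ \E\big[(Y-g(X^\top u))^2\big],
\]
with $g$ nondecreasing. We look for a polynomial-time algorithm that returns a pair $(\hat g,\hat u)$ with error at most $\rho\cdot\OPT+\eps$, for a small factor $\rho$. A constant factor is available for Gaussian designs \cite{WZDD}, and is out of reach for arbitrary designs \cite{ABSS,Daniely}. Most designs met in practice lie between these extremes.

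We show that the factor can be bounded by a single design parameter $k$. Roughly, $k$ is the number of directions in which a sizeable part of the sample can lose its variance, together with the squared range of a linear form. It is logarithmic for a very large class of designs, and it never exceeds $p$. We first describe three settings in which this gives new guarantees.

\subsection{Examples}

\subsubsection{Example 1: Discrete covariates}
Let the covariates be independent binary features, each with variance bounded away from zero. Arguments based on the density of $X^\top u$ near a threshold do not apply, since $X^\top u$ can have large atoms. We obtain error $O(\OPT\log(1/\OPT))+\eps$ against all monotone links, including the step functions that define linear classifiers.

\subsubsection{Example 2: Mixtures and noisy measurements}
The random designs of \cite{DSBR} are Gaussian mixtures with bounded means and well-conditioned covariances. We obtain the same bound for these, with no dependence on the number of components. More generally, let $X$ be any subgaussian vector plus independent $N(0,\sigma^2\I)$ noise, with $\sigma\le1$. Our factor is then $O(\sigma^{-2}\log(e/(\sigma\OPT)))$.

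\subsubsection{Example 3: Biased sampling with corrupted labels}
In positive-unlabeled sampling with prevalence $\pi$, the density of the observed covariates is at most $1/\pi$ times the population density. The same is true after any selection rule that keeps a fraction $\pi$ of the population. Such sampling destroys symmetry and log-concavity, but it increases $k$ by only $O(\log(1/\pi))$ when the population is as in Example 1 or is a Gaussian mixture as in Example 2. Suppose also that the labels satisfy \eqref{eq:model}, and that an adversary then changes a fraction $\eta$ of them. We estimate the regression function with squared error $O(\eta\log^3(e/(\pi\eps)))+\eps$.

\subsection{Prior work}
Under a correctly specified model, the Isotron and its variants \cite{KS,KKKS} alternate between isotonic regression and a gradient-like step. The sparse version in \cite{DSBR} attains the rate $n^{-1/3}$ up to logarithms, which is also the rate proved for the least squares estimator in \cite{BDJ}.

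Without the model, guarantees have been of two types. The first type asks little of the design, but the error is not proportional to $\OPT$. Gollakota et al.\ \cite{GGKS} obtain error $O(W\sqrt{\OPT})+\eps$ for $1$-Lipschitz links and $\norm{u_\star}_2\le W$, under bounded second moments. For halfspaces on the Boolean cube, the bound of Chandrasekaran et al.\ \cite{CKSV} is a power $\OPT^{\Omega(1)}+\eps$. Their algorithm also tolerates corrupted covariates, which ours does not.

The second type is multiplicative and uses the shape of the design. For halfspaces, a constant factor is known in the homogeneous log-concave case \cite{ABL} and in the general Gaussian case \cite{DKS}, and recently in the general log-concave case \cite{Zheng}. Recent work on multi-index models treats Gaussian and log-concave designs \cite{DIKM,DKM}. For an unknown link, Zarifis et al.\ \cite{ZWDD} obtain, under structured designs, a factor depending on upper and lower bounds for the slope. Wang et al.\ \cite{WZDD} obtain a universal constant for monotone links under Gaussian design, and point to non-Gaussian designs as an open problem. A constant is of course better than our logarithm in the cases where it is available. For halfspaces and arbitrary designs, the sampling argument of Kearns and Li \cite{KL} gives a factor nearly linear in $p$. We know of no earlier analogue for an unknown link.

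Our method builds on several ideas. Running the perceptron on rescaled data goes back to \cite{BFKV,DV}. Radial isotropic position \cite{Forster} has been used for learning with noise \cite{DKT} and for computing center points \cite{Cher}. These tools act on all $p$ directions and lose a power of $p$. The rescaling introduced here acts only on directions of small variance. That a large subset has few such directions is in the spirit of Chang's lemma \cite{Chang}, and a small number of bad directions is exploited for sparse regression in \cite{KKMR}. Measuring distance to monotonicity by inverted pairs is standard in property testing \cite{FLNRRS}. Our treatment of random noise uses the update loop of multicalibration \cite{HKRR,GGKS}, with new test functions.

\subsection{Our contributions}
\begin{itemize}
\item We give an algorithm, Rescaled Inversion Descent (RID-SIM), which comes within a factor $O(k)$ of the best sparse Lipschitz single index fit. The result is deterministic and holds for every response vector (Theorem~\ref{thm:main}). A variant competes with all monotone links and all indices, and has factor $O(p)$ on every design (Theorem~\ref{thm:dense}).
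\item For random noise combined with a fraction $\eta$ of corrupted responses, we obtain squared error $O(k^2\eta\log(ek/\eps))+\eps$. This bound does not involve the Lipschitz constant (Theorem~\ref{thm:noise}).
\item We show that $k$ is logarithmic for a class of random designs that is closed under mixing, reweighting and adding independent noise (Proposition~\ref{prop:random} and Theorem~\ref{thm:random}).
\end{itemize}

\section{Main results}
Let $\X\in\R^{n\times p}$ have rows $X_1,\dots,X_n$, and let $\Y\in[0,1]^n$. The profile least squares loss is
\[
\loss(u)=\min_{g\text{ nondecreasing}}\frac1n\norm{\Y-g(\X u)}_2^2=\frac1n\norm{\Y-\iso_{\X u}(\Y)}_2^2 .
\]
For a matrix, $\norm{A}_1$ is the sum of the absolute values of its entries. We write $\ave$ for the average over a list, and $C,c$ for positive universal constants. We fix $C_0=10^8$; no constant has been optimized.

\subsection{Algorithm}\label{sec:alg}
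The algorithm takes parameters $k\ge1$, $s_\star\ge1$, $L\ge1$ and $\eps\in(0,1]$. Set
\begin{equation}\label{eq:par}
h=\frac{1}{\lceil 8/\sqrt\eps\rceil},\qquad \mu=\frac hL,\qquad \gamma^2=\frac{\mu^2}{2s_\star},\qquad \Delta=\frac{\mu^2}{400k},\qquad s=\Big\lceil\frac{4s_\star}{\Delta^2}\Big\rceil .
\end{equation}
Note that $\sqrt\eps/9\le h\le\sqrt\eps/8$. Let $\Psi_s$ keep the $s$ largest entries of a vector in absolute value and set the others to zero.

\paragraph{The inversion list.}
Given $u$, number the observations so that $X_1^\top u\le\dots\le X_n^\top u$, breaking ties in decreasing order of $Y_i$. For two levels $a<b$ in $\{0,h,2h,\dots,1\}$, choose $t\in\{0,\dots,n\}$ so that
\[
U_{ab}=\{i\le t:Y_i\ge b\},\qquad V_{ab}=\{j>t:Y_j\le a\}
\]
have a common size $m_{ab}$. This is possible because the difference of their sizes moves from a nonpositive to a nonnegative value in steps of $0$ or $1$. Whenever $m_{ab}\ge h^2n$, put $\lceil4n/m_{ab}\rceil$ copies of every pair $(i,j)\in U_{ab}\times V_{ab}$ on a list. We call this the \emph{inversion list} of $u$.

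Each listed pair is ordered wrongly by $u$. If $\loss(u)$ is large, we will see that almost all listed pairs are ordered correctly by $u_\star$. Averaging the differences $X_i-X_j$ is still unsafe, because a few wrong pairs can outweigh many correct pairs that have small margins. Algorithm~\ref{alg:rescale} prevents this by shortening some of the vectors before they are averaged.

\paragraph{The rescaling step.}
For vectors $z_1,\dots,z_N\in\R^d$ and weights $a_1,\dots,a_N\in(0,1]$, define the concave function
\[
F_a(A)=\log\det(\I+A)-\ave\big(a_\ell^2\,z_\ell^\top Az_\ell\big)-\gamma^2\norm{A}_1
\]
on the set $\mathcal A=\{A\succeq0:\norm{A}_1\le R_0\}$, where $R_0=10k/\gamma^2$. It can be maximized to any given accuracy in polynomial time \cite{GLS}, and we fix a deterministic method for doing so. The maximizer acts as an inverse covariance matrix on the directions of small variance and ignores the others.

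\begin{algorithm}[ht]
\caption{Rescale$(z_1,\dots,z_N;k,\gamma)$}\label{alg:rescale}
\begin{algorithmic}
\State \textbf{Initialize:} $a_\ell=1$ for all $\ell$.
\Loop
\State Find $A\in\mathcal A$ with $F_a(A)\ge\max_{\mathcal A}F_a-\frac1{10N}$, and set $q_\ell=a_\ell^2z_\ell^\top Az_\ell$.
\State If some $\ell$ has $a_\ell<1$ and $q_\ell<20k$, double one such $a_\ell$.
\State Otherwise, if some $\ell$ has $q_\ell>240k$, halve one such $a_\ell$.
\State Otherwise, return $a_1,\dots,a_N$.
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{Rescaled Inversion Descent (RID-SIM)}\label{alg:main}
\begin{algorithmic}
\State \textbf{Initialize:} $u_0=0$.
\For{$t=0,1,\dots,\lceil2/\Delta\rceil$}
\State Compute $\loss(u_t)$ by isotonic regression, and leave the loop if $\loss(u_t)<\eps$.
\State For the pairs $(i,j)$ on the inversion list of $u_t$, form $z_\ell=4(X_i-X_j)$.
\State Compute $a=\text{Rescale}(z;k,\gamma)$ and the direction $d(u_t)=\ave(a_\ell z_\ell)$.
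\State Set $u_{t+1}=\Psi_s\big(u_t+\frac{\mu}{100k}\,d(u_t)\big)$.
\EndFor
\State Return an iterate $\hat u$ of smallest loss, and its isotonic fit $\hat g$.
\end{algorithmic}
\end{algorithm}

The outer loop of Algorithm~\ref{alg:main} has the same form as the method of \cite{DSBR}, with a different direction. We may take $\hat u$ to be a unit vector: the loss is invariant under positive scaling, and $\loss(v)\le\loss(0)$ for all $v$. We extend $\hat g$ to a nondecreasing step function from $\R$ to $[0,1]$.

\subsection{Guarantees for fixed design $\X$}

\subsubsection{Assumptions}
\paragraph{Assumptions on the design.}
Let $\PP_n$ and $\E_n$ refer to $Z=X_i-X_j$, with $(i,j)$ uniform on $\{1,\dots,n\}^2$. We call $\X$ \emph{$(k,R,\zeta)$-spread} if
\begin{align}
\E_n\big(|\inner vZ|-\sqrt k\big)_+^2&\le\zeta&&\text{whenever }\norm v_2\le1,\ \norm v_1\le R,\label{eq:tail}\\
\PP_n\{Z^\top BZ<\tr B-k\}&\le\zeta&&\text{whenever }0\preceq B\preceq\I,\ \norm B_1\le R.\label{eq:spread}
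\end{align}
Condition \eqref{eq:tail} says that linear forms are essentially bounded by $\sqrt k$. Condition \eqref{eq:spread} says that most pairs of points stay apart under any projection of rank well above $k$. It places no restriction on projections of rank at most $k$, so these may be discrete, clustered or degenerate.

We are free to multiply $\X$ by a scalar first, as this only changes the Lipschitz constant of the link. In particular, \emph{every} design is $(p,\infty,0)$-spread once it is scaled to have diameter at most one.

\paragraph{Assumptions on the signal.}
We compete with pairs $(g_\star,u_\star)$ such that
\begin{equation}\label{eq:signal}
g_\star:\R\to[0,1]\text{ is nondecreasing and $L$-Lipschitz},\qquad\norm{u_\star}_2=1,\qquad\norm{u_\star}_0\le s_\star .
\end{equation}
We write $f^\star=g_\star(\X u_\star)$ and $\err=\frac1n\norm{\Y-f^\star}_2^2$.

\subsubsection{Guarantee for arbitrary responses}

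\begin{theorem}\label{thm:main}
Assume that $\X$ is $(k,R,\zeta)$-spread with
\begin{equation}\label{eq:Rzeta}
R=C_0\,(ks_\star L^2/\eps)^2,\qquad\zeta=\eps^2/C_0 .
\end{equation}
Then for every $\Y\in[0,1]^n$ and every $(g_\star,u_\star)$ satisfying \eqref{eq:signal}, the output of Algorithm~\ref{alg:main} satisfies
\[
\loss(\hat u)\le\max\{C_0\,k\cdot\err,\ \eps\}.
\]
The vector $\hat u$ has $O(s_\star k^2L^4/\eps^2)$ nonzero entries. The running time is polynomial in the input length, $k$, $L$ and $1/\eps$.
\end{theorem}

The approximation factor depends only on $k$. The Lipschitz and sparsity assumptions can be dropped if the design is spread in all directions.

\begin{theorem}\label{thm:dense}
Assume that the data are rational and that $\X$ is $(k,\infty,\eps^2/C_0)$-spread. In time polynomial in the input length, $k$ and $1/\eps$, one can find $\hat u$ with
\[
\loss(\hat u)\le\max\Big\{C_0\,k\cdot\min_{u\in\R^p}\loss(u),\ \eps\Big\}.
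\]
In particular, this holds for every design with $k=p$.
\end{theorem}

Some dependence on $k$ is necessary. For binary responses, $\min_u\loss(u)$ is within a factor of four of the smallest misclassification rate of a halfspace, which is NP-hard to approximate within any constant \cite{ABSS}.

\subsubsection{Guarantee for noisy and corrupted responses}
Random noise counts towards $\err$ in Theorem~\ref{thm:main}. It can be separated from the systematic error. Suppose that
\begin{equation}\label{eq:noise}
Y_i=f^\star_i+\varepsilon_i+o_i\in[0,1],\qquad\frac1n\norm o_1\le\eta,
\end{equation}
where the $\varepsilon_i\in[-1,1]$ are independent with mean zero. The vector $o$ is otherwise arbitrary and may depend on $\varepsilon$. This covers a misspecified regression function, as well as an adversary who sees the sample and changes $\eta n$ responses.

\begin{theorem}\label{thm:noise}
Assume \eqref{eq:signal} and \eqref{eq:noise}, and let $\delta\in(0,1)$. Assume that $\X$ is $(k,R,\zeta)$-spread with $\zeta\le c(\eps/k^2)^4$, and that $R$ and $n/\log(2p/\delta)$ are at least $(Cks_\star L/\eps)^C$. An algorithm with running time as in Theorem~\ref{thm:main} returns a sparse single index fit such that, with probability at least $1-\delta$,
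\[
\frac1n\norm{\hat g(\X\hat u)-g_\star(\X u_\star)}_2^2\le Ck^2\log(ek/\eps)\cdot\eta+\eps .
\]
\end{theorem}

For steep links an error of order $\eta$ is unavoidable, because the adversary can turn one threshold function into another that differs from it at $\eta n$ points.

These results also bound the error in the index, under the identifiability condition of \cite{DSBR}. That condition asks that
\[
\tfrac1n\norm{g(\X u)-f^\star}_2^2\ge\alpha L^2\norm{u-u_\star}_2^2
\]
for all nondecreasing $g$ and all unit vectors $u$ of the working sparsity with $\norm{u-u_\star}_2\ge\eps_n$. Under it, Theorem~\ref{thm:main} gives $\norm{\hat u-u_\star}_2^2\le\eps_n^2+(4C_0k\,\err+2\eps)/(\alpha L^2)$ by the triangle inequality. Theorem~\ref{thm:noise} gives the corresponding bound in terms of $\eta$.

\subsection{Guarantees with random design $\X$}

\subsubsection{Assumptions}
Let $(X_i,Y_i)$ be independent copies of $(X,Y)$, with $Y\in[0,1]$. Fix $\theta\in\{1,2\}$ and $\kappa,\Lambda\ge1$. We assume that, for some $x_0\in\R^p$,
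\begin{align}
\PP\{|\inner v{X-x_0}|\ge t\}&\le\Lambda\,e^{-(t/\kappa)^\theta}&&\text{for }\norm v_2\le1,\ t\ge0,\label{eq:ptail}\\
\PP\{(X-y)^\top B(X-y)\le\tr B\}&\le\Lambda\,e^{-(\sqrt{\tr B}/\kappa)^\theta}&&\text{for }0\preceq B\preceq\I,\ y\in\R^p.\label{eq:pspread}
\end{align}
Nothing is assumed about the dependence of $Y$ on $X$. The next lemma shows how broad these conditions are.

\begin{lemma}\label{lem:examples}
\textup{(a)} Suppose that $\mathrm{Cov}(X)\succeq9\I$, that $\norm{\E X-x_0}_2\le\kappa/2$, and that
\[
\PP\{|\varphi(X)-\E\varphi(X)|\ge t\}\le4e^{-(2t/\kappa)^\theta}\qquad(t\ge0)
\]
for all convex $1$-Lipschitz $\varphi$. Then \eqref{eq:ptail} and \eqref{eq:pspread} hold with $\Lambda=4$.

\textup{(b)} The laws satisfying \eqref{eq:ptail} and \eqref{eq:pspread} with given $x_0,\theta,\kappa,\Lambda$ are closed under mixing. Reweighting by a density at most $\Lambda'$ replaces $\Lambda$ by $\Lambda\Lambda'$. Adding an independent vector that satisfies only \eqref{eq:ptail} replaces $(\kappa,\Lambda)$ by $(2\kappa,2\Lambda)$, with the two centers added.
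\end{lemma}

After scaling, part (a) holds with $\theta=2$ and a dimension-free $\kappa$ for well-conditioned Gaussians. The same is true for independent bounded coordinates with variances bounded below, by Talagrand's inequality (see \cite{Ledoux}). It holds with $\theta=1$ for every isotropic log-concave law, since a Poincar\'e inequality implies exponential concentration \cite{Ledoux} and these laws have a bounded Poincar\'e constant \cite{BKL}. Together with part (b), this covers Examples 1--3.

\subsubsection{Approximation guarantees}

\begin{proposition}\label{prop:random}
Assume \eqref{eq:ptail} and \eqref{eq:pspread}. Let $R\ge1$ and $\zeta,\delta\in(0,1)$. If $n\ge C\kappa^4R^4\zeta^{-2}\log^5(enp\Lambda/\delta)$, then with probability at least $1-\delta$ the design $\X$ is $(k,R,\zeta)$-spread with
\[
k=4\kappa^2\log^{2/\theta}(32\kappa^2\Lambda/\zeta).
\]
\end{proposition}

Thus $k$ depends on neither $p$ nor $R$. The case $R=\infty$ is the same as $R=p^2$.

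\begin{theorem}\label{thm:random}
Let $\eps,\delta\in(0,1)$. In each case below, the algorithm runs in time polynomial in the length of the sample, and its guarantee holds with probability at least $1-\delta$.

\textup{(a)} Assume \eqref{eq:ptail} and \eqref{eq:pspread}, and let $\OPT$ be the infimum of the risk over the class \eqref{eq:signal}. From $\mathrm{poly}(s_\star,L,\kappa,1/\eps,\log(p\Lambda/\delta))$ observations one can compute $(\hat g,\hat u)$ with
\begin{equation}\label{eq:risk}
\E\big[(Y-\hat g(X^\top\hat u))^2\big]\le C\kappa^2\,\OPT\,\log^{2/\theta}\!\Big(\frac{e\kappa\Lambda}{\OPT}\Big)+\eps .
\end{equation}

\textup{(b)} If in addition the data are rational, then \eqref{eq:risk} holds with $\OPT$ taken over all indices and all nondecreasing links, from $\mathrm{poly}(p,\kappa,1/\eps,\log(\Lambda/\delta))$ observations.

\textup{(c)} For rational data from an arbitrary distribution, $\mathrm{poly}(p,1/\eps,\log(1/\delta))$ observations give risk at most $Cp\cdot\OPT+\eps$, with $\OPT$ as in \textup{(b)}.
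\end{theorem}

Part (a) also covers discontinuous links when $X^\top u_\star$ has a density bounded by $D$. Averaging $g_\star$ over windows of length $1/L$ makes it $L$-Lipschitz and changes it by at most $D/L$ in mean absolute value. For binary $Y$, the set $\{x:\hat g(x^\top\hat u)>1/2\}$ is a halfspace whose error rate is at most four times the risk. Hence part (b) learns halfspaces on the Boolean cube with error $O(\OPT\log(e/\OPT))+\eps$.

\subsection{Proof of Theorem~\ref{thm:main}}
The proof rests on two lemmas, which are proved in Appendix~\ref{app}. The first says that the inversion list is diffuse, and that few of its pairs disagree with any vector close to $\Y$.

\begin{lemma}\label{lem:inv}
Suppose $\loss(u)\ge\eps$. The length $N$ of the inversion list of $u$ satisfies $4\le N\le5n^2/h^2$, and:
\begin{enumerate}
\item[(i)] every listed pair has $\inner u{X_i-X_j}\le0$;
\item[(ii)] no pair makes up more than a fraction $1/(h^4n^2)$ of the list;
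\item[(iii)] for every $f\in\R^n$, the fraction of the list with $f_i-f_j<h/3$ is at most $330\cdot\frac1n\norm{\Y-f}_2^2/\loss(u)$.
\end{enumerate}
\end{lemma}

The second lemma is the main step. After rescaling, no linear form can be dominated by a fraction of the list much smaller than $1/k$.

\begin{lemma}\label{lem:rescale}
Let $z_1,\dots,z_N\in\R^d$ with $N\ge4$, and let $k\ge1$ and $0<\gamma\le1$. Algorithm~\ref{alg:rescale} stops after $O(Nd\log(1+R_0))$ steps. Suppose that, for some $\rho^2\le1/90$:
\begin{enumerate}
\item[(a)] if $0\preceq B\preceq\I$ and $\norm B_1\le2R_0^2$, then $z_\ell^\top Bz_\ell\ge16(\tr B-k)$ for at least $3N/4$ indices $\ell$;
\item[(b)] if $\norm v_2\le1$ and $\norm v_1\le2R_0$, then $\ave(|\inner v{z_\ell}|-4\sqrt k)_+^2\le\rho^2$.
\end{enumerate}
Then at least $3N/4$ of the returned weights equal one. Moreover, let $w\neq0$, put $\xi_\ell=a_\ell\inner w{z_\ell}$, and suppose that $\ave\xi_\ell^2\ge\gamma^2\norm w_1^2$. Then there is $\sigma\ge\gamma\norm w_1$ such that, with $M=20\sqrt k$,
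\begin{equation}\label{eq:balanced}
\ave|\xi_\ell|\ge\frac{\sigma}{10M},\qquad\ave\big(|\xi_\ell|-M\sigma\big)_+^2\le\rho^2\sigma^2 .
\end{equation}
\end{lemma}

We use the signal assumption \eqref{eq:signal} only through its consequence
\begin{equation}\label{eq:margin}
f^\star_i-f^\star_j\le L\inner{u_\star}{X_i-X_j}\quad\text{whenever }f^\star_i>f^\star_j .
\end{equation}

\begin{lemma}\label{lem:dir}
Let $\X$ be as in Theorem~\ref{thm:main}. Let $f^\star\in\R^n$ and an $s_\star$-sparse unit vector $u_\star$ satisfy \eqref{eq:margin}. If $\loss(u)\ge\max\{C_0k\,\err,\eps\}$, then the direction $d=d(u)$ of Algorithm~\ref{alg:main} satisfies
\[
\inner ud\le0,\qquad\inner{u_\star}d\ge\mu/4,\qquad|\inner vd|\le5\sqrt k\quad\text{for }\norm v_2\le1,\ \norm v_1\le R .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:inv}(ii), the list average of a nonnegative function is at most $h^{-4}$ times its $\E_n$-average. We have $\zeta h^{-4}\le9^4/C_0<10^{-4}$. Also $R_0\le1620\,ks_\star L^2/\eps$, so $2R_0^2\le R$. Hence \eqref{eq:tail} and \eqref{eq:spread} give hypotheses (a) and (b) of Lemma~\ref{lem:rescale}, with $\rho=1/25$. The bound in (b) holds for all $\norm v_1\le R$, and it gives $|\inner vd|\le\ave|\inner v{z_\ell}|\le5\sqrt k$. The first claim follows from Lemma~\ref{lem:inv}(i).

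Put $\xi_\ell=a_\ell\inner{u_\star}{z_\ell}$. By Lemma~\ref{lem:inv}(iii) and \eqref{eq:margin}, we have $\inner{u_\star}{z_\ell}\ge\mu$ outside a fraction
\[
\alpha\le\frac{330}{C_0k}\le\frac1{100M^2}
\]
of the list. At least half of the list therefore has $a_\ell=1$ and $\xi_\ell\ge\mu$. It follows that $\ave|\xi_\ell|\ge\mu/2$ and $\ave\xi_\ell^2\ge\mu^2/2\ge\gamma^2\norm{u_\star}_1^2$, so \eqref{eq:balanced} applies. By Cauchy--Schwarz, the negative parts satisfy
\[
\ave(\xi_\ell)_-\le\alpha M\sigma+\sqrt\alpha\,\rho\sigma\le\frac\sigma{40M}\le\frac14\ave|\xi_\ell| .
\]
Thus $\inner{u_\star}d=\ave|\xi_\ell|-2\ave(\xi_\ell)_-\ge\frac12\ave|\xi_\ell|\ge\mu/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma 1 of Liu and Barber \cite{LB} states that, for all $x$ and all $s_\star$-sparse $w$,
\[
\inner{x-\Psi_s(x)}{w-\Psi_s(x)}\le\tfrac12\sqrt{s_\star/s}\,\norm{w-\Psi_s(x)}_2^2 .
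\]
Expanding $\norm{x-w}_2^2$ around $\Psi_s(x)$, and using $\sqrt{s_\star/s}\le\Delta/2$, we get
\begin{equation}\label{eq:HT}
(1-\Delta/2)\,\norm{\Psi_s(x)-u_\star}_2^2\le\norm{x-u_\star}_2^2 .
\end{equation}

Suppose that $\loss(u_t)\ge\max\{C_0k\,\err,\eps\}$ and $\norm{u_t-u_\star}_2\le1$. Let $S$ be the union of the supports of $u_t$, $u_{t+1}$ and $u_\star$. Since $\sqrt{|S|}\le\sqrt{3s}\le R$, Lemma~\ref{lem:dir} gives $\norm{d_S}_2\le5\sqrt k$ for $d=d(u_t)$. With $x=u_t+\frac\mu{100k}d_S$, the same lemma gives
\[
\norm{x-u_\star}_2^2\le\norm{u_t-u_\star}_2^2-\frac{\mu^2}{200k}+\frac{\mu^2}{400k}=\norm{u_t-u_\star}_2^2-\Delta .
\]
The vector $u_{t+1}$ is a hard-thresholding of $x$. So \eqref{eq:HT} and $\norm{u_t-u_\star}_2\le1$ imply
\[
\norm{u_{t+1}-u_\star}_2^2\le\norm{u_t-u_\star}_2^2-\Delta/2 .
\]
We start from $\norm{u_0-u_\star}_2=1$, so this cannot happen for all $t\le\lceil2/\Delta\rceil$. Some iterate therefore has the claimed loss. The sparsity and running time follow from \eqref{eq:par} and Lemmas~\ref{lem:inv} and~\ref{lem:rescale}.
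\end{proof}

\section{Discussion}
Up to logarithmic factors, robust fitting of the monotone single index model does not need symmetry, log-concavity, independence or a density. The reason is that Lemma~\ref{lem:rescale} applies to \emph{every} sizeable part of the sample, so we never have to understand the shape of the region in which the current fit is wrong.

Several questions remain open. We do not know whether the logarithm in \eqref{eq:risk} can be replaced by a constant for the whole class of designs. Improving the linear dependence on $k$ in Theorem~\ref{thm:dense} by a polynomial factor would, at $k=p$, improve on the classical factor for halfspaces. Our sample sizes and running times are polynomials of high degree, and we have run no experiments. In particular, for a correctly specified and identifiable model, the rate in \cite{DSBR} is faster than the one implied by Theorem~\ref{thm:noise}. Finally, we allow corruption of the responses only.

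\appendix
\section{Additional proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:inv}}
Part (i) holds because $i\le t<j$ for every listed pair.

\paragraph{Length of the list.}
Let $\Y^\uparrow$ be the increasing rearrangement of $\Y$. On a group of tied values of $X_i^\top u$, the sequence $\Y$ is nonincreasing and $\Y^\uparrow$ is nondecreasing. Replacing $\Y^\uparrow$ by its average on each group therefore does not increase its distance to $\Y$. The result is a nondecreasing function of $X_i^\top u$, so
\[
\loss(u)\le\frac1n\sum_i d_i^2,\qquad d_i=|Y_i-Y_i^\uparrow| .
\]

Fix $a<b$, with its cut point $t$. Among the first $t$ responses at most $t-m_{ab}$ are $\le a$, and among the others exactly $m_{ab}$ are. So at most $t$ responses are $\le a$, and $Y^\uparrow_i\le a$ forces $i\le t$. In the same way, $Y_i^\uparrow\ge b$ forces $i>t$. Hence, if both $a$ and $b$ lie in the closed interval between $Y_i$ and $Y_i^\uparrow$, then $i\in U_{ab}\cup V_{ab}$.

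That interval contains at least $d_i/h-1$ levels. When $d_i\ge4h$, it thus contains at least $3d_i^2/(16h^2)$ pairs of levels. Summing over $i$,
\[
\loss(u)\le16h^2+\frac{32h^2}{3n}\sum_{a<b}m_{ab} .
\]
There are at most $h^{-2}$ pairs of levels, so the terms with $m_{ab}<h^2n$ contribute at most $11h^2$. Let $m$ be the sum of the remaining $m_{ab}$. Since $27h^2\le\eps/2\le\loss(u)/2$, we obtain
\begin{equation}\label{eq:m}
m\ge\frac{n\,\loss(u)}{22h^2} .
\end{equation}
The number of copies $\lceil4n/m_{ab}\rceil$ lies between $4n/m_{ab}$ and $5n/m_{ab}$. Therefore $4nm\le N\le5nm\le5n^2/h^2$. By \eqref{eq:m} and $\loss(u)\ge64h^2$, we also have $N\ge11n^2$.

\paragraph{Part (ii).}
A given pair is listed at most $5/h^2$ times for each pair of levels, and so at most $5/h^4$ times in all. Now divide by $N\ge11n^2$.

\paragraph{Part (iii).}
Call $i\in U_{ab}$ \emph{wrong} if $f_i<b-(b-a)/3$, and call $j\in V_{ab}$ wrong if $f_j>a+(b-a)/3$. If neither is wrong, then $f_i-f_j\ge h/3$.

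Let $e_i=Y_i-f_i$. If $i$ is wrong in $U_{ab}$, then $b\in(f_i,Y_i]$ and $h\le b-a<3e_i$. This leaves at most $e_i/h+1\le4e_i/h$ choices of $b$, and then at most $3e_i/h$ choices of $a$. The case of $V_{ab}$ is symmetric and requires $e_i<0$. So each index $i$ is wrong for at most $12e_i^2/h^2$ pairs of levels. Each time, it is involved in at most $m_{ab}\cdot5n/m_{ab}=5n$ entries of the list. The fraction to be bounded is thus at most
\[
\frac{60\,n\,\norm e_2^2/h^2}{4nm}\le\frac{330\,\norm e_2^2}{n\,\loss(u)},
\]
by \eqref{eq:m}.\qed

\subsection{Proof of Lemma~\ref{lem:rescale}}
Write $\iota=1/(10N)\le1/40$.

\paragraph{Termination.}
Consider the potential
\[
\Theta=F_a(A)+120k\cdot\ave(\log_2a_\ell).
\]
Keep $A$ fixed for the moment. A doubling step lowers $F_a(A)$ by $3q_\ell/N<60k/N$ and raises the second term by $120k/N$. A halving step raises $F_a(A)$ by $\frac34q_\ell/N>180k/N$ and lowers the second term by $120k/N$. Recomputing $A$ then loses at most $\iota$. So $\Theta$ increases by at least $1/N$ at each step. It starts at or above $-\iota$ and never exceeds $d\log(1+R_0)$.

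\paragraph{Few weights are changed.}
Let $D=\{\ell:a_\ell<1\}$. Suppose that $|D|\le N/2$ at some step, and let
\[
B=A(\I+A)^{-1},\qquad r=\tr B .
\]
The matrix $A/2$ is feasible, and $\log\frac{1+x}{1+x/2}\le\frac x{1+x}$ for $x\ge0$. Thus $F_a(A/2)\le F_a(A)+\iota$ gives
\begin{equation}\label{eq:upper}
\ave q_\ell+\gamma^2\norm A_1\le2r+2\iota .
\end{equation}
We have $0\preceq B\preceq\I$ and $B\preceq A$. Also $B=A-A(\I+A)^{-1}A$, and the entries of $(\I+A)^{-1}$ lie in $[-1,1]$, so $\norm B_1\le R_0+R_0^2\le2R_0^2$. By hypothesis (a), at least $N/4$ indices have both $a_\ell=1$ and $z_\ell^\top Bz_\ell\ge16(r-k)$. Hence $\ave q_\ell\ge4(r-k)$. Comparing with \eqref{eq:upper} gives $r\le2k+\iota$, and therefore
\begin{equation}\label{eq:5k}
\ave q_\ell+\gamma^2\norm A_1\le5k .
\end{equation}

If no doubling is possible, then $q_\ell\ge20k$ on $D$, and \eqref{eq:5k} gives $|D|\le N/4$. Only a halving step can enlarge $D$. It is taken only when no doubling is possible, so afterwards $|D|\le N/4+1\le N/2$. By induction, $|D|\le N/2$ throughout. At termination we therefore have
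\[
|D|\le N/4,\qquad\norm A_1\le R_0/2,\qquad\max_\ell q_\ell\le240k .
\]

\paragraph{Proof of \eqref{eq:balanced}.}
For the final $A$, put
\[
\sigma^2=\max\big\{w^\top(\I+A)^{-1}w,\ \gamma^2\norm w_1^2\big\}.
\]
We claim that $\ave\xi_\ell^2\ge\sigma^2/4$. This holds by hypothesis if the second term attains the maximum. Otherwise $\norm{ww^\top/\sigma^2}_1\le\gamma^{-2}\le R_0/2$, so $A+ww^\top/\sigma^2$ is feasible. Passing to this matrix raises $\log\det(\I+A)$ by exactly $\log2$. Near-optimality of $A$ then gives
\[
\ave\xi_\ell^2+\gamma^2\norm w_1^2\ge(\log2-\iota)\sigma^2\ge\sigma^2/2 ,
\]
and the claim follows from $\ave\xi_\ell^2\ge\gamma^2\norm w_1^2$.

Next let $v=(\I+A)^{-1}w/\sigma$. Then
\[
w/\sigma=v+Av,\qquad\norm v_2^2+v^\top Av\le1 .
\]
Moreover $\norm v_1\le\norm w_1/\sigma+\norm A_1\norm v_\infty\le1/\gamma+R_0\le2R_0$. By Cauchy--Schwarz for the form $A$, the quantities $y_\ell=|\xi_\ell|/\sigma$ satisfy
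\[
y_\ell\le|\inner v{z_\ell}|+a_\ell\,|v^\top Az_\ell|\le|\inner v{z_\ell}|+\sqrt{q_\ell}\le|\inner v{z_\ell}|+16\sqrt k .
\]
Hypothesis (b) now gives $\ave(y_\ell-M)_+^2\le\rho^2$, which is the second inequality in \eqref{eq:balanced}. Finally, $y^2\le2My+4(y-M)_+^2$ for all $y\ge0$. Hence $\ave y_\ell\ge(\frac14-4\rho^2)/(2M)\ge1/(10M)$.\qed

\subsection{Proof of Theorem~\ref{thm:dense}}
Let $f^\star\in[0,1]^n$ be a least squares fit over all indices and links, so that $\err=\min_u\loss(u)$. The system
\[
\inner u{X_i-X_j}\ge1\quad\text{whenever }f_i^\star>f_j^\star
\]
is feasible. It therefore has a nonzero solution of norm at most $L$, where $\log L$ is a fixed polynomial in the input length \cite{GLS}. Normalizing this solution gives a unit vector $u_\star$ that satisfies \eqref{eq:margin}. Thus Lemma~\ref{lem:dir} applies with $s_\star=p$ and this $L$. The time needed to compute $d(u)$ depends on $L$ only through $\log L$, since $L$ enters only through $\gamma$ and $R_0$.

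Run the ellipsoid method from the ball of radius $2$ about the origin. At the current center $u$, stop if $\loss(u)<\eps$ or $d(u)=0$. Otherwise keep the halfspace $\{u':\inner{u'-u}{d(u)}\ge0\}$. If $\loss(u)\ge\max\{C_0k\,\err,\eps\}$, then by Lemma~\ref{lem:dir} we have $d(u)\ne0$, and this halfspace contains the ball of radius $\mu/(20\sqrt k)$ about $u_\star$. By the usual volume argument, this can happen for at most $Cp^2\log(ekL/\eps)$ consecutive steps. We run for one step more than this and return the center of smallest loss.\qed

\subsection{Proof of Theorem~\ref{thm:noise}}
We first compute a vector $m\in[0,1]^n$ that is close to $f^\star$ in $\ell_1$ norm, and then run Algorithm~\ref{alg:main} on $m$. Until the last step we replace \eqref{eq:par} by
\[
h=\frac1{\lceil C_1k^2/\eps\rceil},\qquad\gamma=\frac h{L\sqrt{s_\star k}},\qquad\beta=\gamma h^3,
\]
where $C_1$ is a large constant. The assumptions of the theorem allow us to take $\zeta\le h^4/64$, $h^2n\ge4$ and $R\ge2(160k/\gamma^2)^2$. Let $\bar X$ be the mean of the rows of $\X$, and put
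\[
z_i=8\,(X_i-\bar X,\,1)\in\R^{p+1}.
\]

\paragraph{Step 1: Every large subset can be rescaled.}
We check that, if $|J|\ge h^2n$, the list $(z_i)_{i\in J}$ satisfies the hypotheses of Lemma~\ref{lem:rescale} with $16k$ in place of $k$ and with $\rho=h$.

For (a), let $B'$ be the upper left $p\times p$ block of $B$, so that $\tr B'\ge\tr B-1$. If $z_i^\top Bz_i$ and $z_j^\top Bz_j$ are both less than $16(\tr B-16k)$, then the triangle inequality gives
\[
(X_i-X_j)^\top B'(X_i-X_j)<\tr B-16k\le\tr B'-k .
\]
By \eqref{eq:spread}, there are at most $\sqrt\zeta\,n\le|J|/4$ such indices.

For (b), Jensen's inequality and \eqref{eq:tail} give
\begin{equation}\label{eq:single}
\frac1n\sum_i\big(|\inner v{X_i-\bar X}|-\sqrt k\big)_+^2\le\zeta\qquad(\norm v_2\le1,\ \norm v_1\le R).
\end{equation}
This implies (b), because $8\sqrt k+8\le4\sqrt{16k}$ and $64\zeta/h^2\le h^2$. It also shows that $\frac1n\sum_iz_{ij}^2\le V:=300k$ for each coordinate $j$. From now on $M=80\sqrt k$.

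\paragraph{Step 2: The procedure.}
Start from $m=0$. In each round, round the entries of $m$ to the nearest multiple of $h$, and group the indices by rounded value. For each group $J_0$, build a chain $J_0\supset J_1\supset\cdots$ as follows. While $|J_r|\ge h^2n$, run Rescale$((z_i)_{i\in J_r};16k,\gamma)$, and let $J_{r+1}$ consist of the indices whose weight is less than one. By Step 1, $|J_{r+1}|\le|J_r|/4$. So each chain has at most $1+\log_2(1/h)$ rescaled sets.

Each rescaled set $J$, with weights $a$, and each coordinate $j\le p+1$ define a test vector $\phi_i=a_iz_{ij}\mathbf 1\{i\in J\}$. There are at most $Q=4(p+1)/h^2$ test vectors in a round, and each has $\frac1n\norm\phi_2^2\le V$. If $\frac1n|\inner\phi{\Y-m}|\le\beta$ for all of them, stop. Otherwise take one that violates this bound, add $\pm(\beta/V)\phi$ to $m$ with the sign of the inner product, and clip the entries to $[0,1]$. This lowers $\frac1n\norm{\Y-m}_2^2$ by at least $\beta^2/V$. Hence there are at most $T=V/\beta^2$ updates.

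\paragraph{Step 3: The random noise.}
Given $\X$, the test vectors of a round are determined by the earlier choices of test vector and sign. They therefore all belong to a set of at most $(2Q)^{T+1}$ vectors that does not depend on $\Y$. By Hoeffding's inequality and the assumption on $n$, with probability at least $1-\delta$ every $\phi$ in this set has $\frac1n|\inner\phi\varepsilon|\le\beta$. On this event, each rescaled set $J$ of the last round satisfies
\begin{equation}\label{eq:calib}
\big\|\ave_J\,a_iz_i\,(f_i^\star+o_i-m_i)\big\|_\infty\le2\beta/h^2=2\gamma h .
\end{equation}

\paragraph{Step 4: The error on one set.}
Put $x_i=\inner{u_\star}{X_i-\bar X}$. Let $g(x)=g_\star(x+\bar X^\top u_\star)$ for $|x|\le\sqrt k+1$. Outside this interval, continue $g$ with slope $L$ until it reaches $0$ on the left and $1$ on the right. By \eqref{eq:single}, $f_i:=g(x_i)$ differs from $f_i^\star$ for at most $\zeta n$ indices. We absorb the difference into $o$. Then \eqref{eq:calib} holds with $f$ in place of $f^\star$, and $\frac1n\norm o_1\le\eta+\zeta$ and $\norm o_\infty\le2$.

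Fix a rescaled set $J$ of the last round, and let $b$ be its rounded value. All averages in this step are over $J$, and we write $\eta_J=\ave|o_i|$. We claim that
\begin{equation}\label{eq:oneset}
\ave a_i|f_i-b|\le161\,M^2(\eta_J+2h).
\end{equation}
Choose $t$ with $g(t)=b$ and $|t|\le\sqrt k+2$. Let $w=(u_\star,-t)/8$. Then $\xi_i:=a_i\inner w{z_i}=a_i(x_i-t)$ and $\gamma\norm w_1\le h/L$.

If $\ave\xi_i^2<\gamma^2\norm w_1^2$, then $\ave a_i|f_i-b|\le L\ave|\xi_i|\le h$, and \eqref{eq:oneset} holds. Otherwise \eqref{eq:balanced} holds for some $\sigma\ge\gamma\norm w_1$. Write
\[
f_i+o_i-m_i=(f_i-b)+r_i,\qquad|r_i|\le|o_i|+h\le3 .
\]
By monotonicity, $\xi_i(f_i-b)\ge0$. Pairing the vector in \eqref{eq:calib} with $w$ and using \eqref{eq:balanced}, we get
\[
\Sigma:=\ave|\xi_i||f_i-b|\le2h\sigma+\ave|\xi_i||r_i|\le2h\sigma+M\sigma(\eta_J+h)+3h\sigma\le M\sigma(\eta_J+2h).
\]

Let $\tau=\sigma/(40M)$, so that $\ave|\xi_i|\ge4\tau$. By symmetry, we may assume that $\ave(\xi_i)_+\ge2\tau$. Then $\ave\xi_i\mathbf 1\{x_i>t+\tau\}\ge\tau$, and monotonicity gives $g(t+\tau)-b\le\Sigma/\tau$. This bounds $f_i-b$ whenever $x_i\le t+\tau$. When $x_i>t+\tau$, we have instead $a_i(f_i-b)\le\xi_i(f_i-b)/\tau$. Therefore
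\[
\ave a_i(f_i-b)_+\le2\Sigma/\tau\le80M^2(\eta_J+2h).
\]
The last coordinate of \eqref{eq:calib} gives $|\ave a_i(f_i-b)|\le\eta_J+2h$. These two bounds imply \eqref{eq:oneset}.

\paragraph{Step 5: Conclusion.}
Apart from at most $(1+1/h)h^2n\le2hn$ indices left over at the ends of the chains, every index has weight one in some rescaled set. Every index belongs to at most $1+\log_2(1/h)$ rescaled sets, and the sizes of these sets sum to at most $4n/3$. Multiplying \eqref{eq:oneset} by $|J|/n$ and summing, we obtain
\[
\frac1n\norm{m-f^\star}_2^2\le\frac1n\norm{m-f^\star}_1\le Ck\big(\eta\log(1/h)+h\big).
\]
Now apply Theorem~\ref{thm:main} to the responses $m$, with accuracy $\eps/4$. By the triangle inequality,
\[
\frac1n\norm{\hat g(\X\hat u)-f^\star}_2^2\le Ck^2\big(\eta\log(1/h)+h\big)+\eps/2 .
\]
For $C_1$ large enough, this is the stated bound.\qed

\subsection{Proofs for random design}

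\begin{proof}[Proof of Lemma~\ref{lem:examples}]
(a) Both bounds are trivial when the exponent on the right is at most one in absolute value, since $4/e>1$. For $t>\kappa$, the event in \eqref{eq:ptail} is a deviation of a linear form from its mean by at least $t/2$, which proves \eqref{eq:ptail}.

For $\tr B>\kappa^2$, take $\varphi(x)=\norm{B^{1/2}(x-y)}_2$, which is convex and $1$-Lipschitz. We have $\E\varphi(X)^2\ge9\tr B$, and integrating the tail bound gives $\mathrm{Var}\,\varphi(X)\le2\kappa^2$. Thus $\E\varphi(X)\ge2\sqrt{\tr B}$. The event in \eqref{eq:pspread} is therefore a deviation by at least $\sqrt{\tr B}$.

(b) Both conditions are upper bounds on the probabilities of fixed sets, which gives the first two statements. For a sum, \eqref{eq:ptail} follows from a union bound, and \eqref{eq:pspread} follows by conditioning on the added vector.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:random}]
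Let $Z=X-X'$ with $X'$ an independent copy of $X$. Put $\lambda=\log(32\kappa^2\Lambda/\zeta)$ and $k_0=\kappa^2\lambda^{2/\theta}$, so that $k=4k_0\ge k_0+1$. Define
\[
\psi_B(Z)=\min\big\{1,(\tr B-k_0-Z^\top BZ)_+\big\},\qquad\chi_v(Z)=\big(|\inner vZ|-\sqrt k\big)_+^2 .
\]
The function $\psi_B$ dominates the indicator of the event in \eqref{eq:spread}. It vanishes if $\tr B\le k_0$. Otherwise, conditioning on $X'$ in \eqref{eq:pspread} gives $\E\psi_B(Z)\le\Lambda e^{-\lambda}\le\zeta/2$.

By \eqref{eq:ptail}, $\PP\{|\inner vZ|>t\}\le2\Lambda e^{-(t/2\kappa)^\theta}$. Since $(a+b)^\theta\ge a^\theta+b^\theta$ for $a,b\ge0$,
\[
\E\chi_v(Z)\le2\Lambda e^{-\lambda}\int_0^\infty2x\,e^{-(x/2\kappa)^\theta}\,dx\le16\kappa^2\Lambda e^{-\lambda}=\zeta/2 .
\]

It remains to pass to empirical averages. Let $K=\kappa\log(enp\Lambda/\delta)$. With probability at least $1-\delta/2$, we have $\norm{X_i-x_0}_\infty\le K$ for all $i$. We may therefore multiply $\psi_B$ and $\chi_v$ by $\mathbf 1\{\norm Z_\infty\le2K\}$, which does not increase their means. On this set, $\psi_B$ is a $1$-Lipschitz function of $\inner B{\I-ZZ^\top}$, and $\chi_v$ is a $4RK$-Lipschitz function of $\inner vZ$. Both are bounded by $4R^2K^2$. The linear forms have coefficient vectors of $\ell_1$ norm at most $R$, and features bounded by $1+4K^2$ and $2K$ respectively.

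By Hoeffding's representation, an average over pairs $i\ne j$ is an average of sample means of $\lfloor n/2\rfloor$ independent pairs. Symmetrization, contraction and the maximal inequality over the at most $p^2$ features then bound the expected uniform deviation by $CR^2K^2\sqrt{\log(2p)/n}$. By the bounded differences inequality, with probability at least $1-\delta/2$ the uniform deviation is at most
\[
CR^2K^2\sqrt{\log(2p/\delta)/n}\le\zeta/4 .
\]
The pairs with $i=j$ contribute at most $1/n\le\zeta/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
A monotone single index function $f$ with values in $[0,1]$ equals $\int_0^1\mathbf 1\{f>a\}\,da$, an average of indicators of halfspaces. Halfspaces with $s$-sparse normal vectors have VC dimension $O(s\log(ep))$. By contraction and bounded differences, with probability at least $1-\delta/2$ the empirical and true risks of all such functions with $s$-sparse index differ by at most
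\[
\omega=C\sqrt{\big(s\log(ep)+\log(2/\delta)\big)/n}.
\]

For (a), consider each $\eps_j=2^{-j}$ in $(\eps/4,1]$. Let $k_j$ be given by Proposition~\ref{prop:random} with $\zeta=\eps_j^2/C_0$. Run Algorithm~\ref{alg:main} with parameters $(k_j,\eps_j)$, and keep the fit of smallest empirical risk. For polynomially large $n$, with probability at least $1-\delta/2$ the design satisfies \eqref{eq:Rzeta} and is spread for all $j$.

Choose $j$ with $\eps_j\le\max\{\OPT,\eps/2\}<2\eps_j$. Then $k_j\le C\kappa^2\log^{2/\theta}(e\kappa\Lambda/\OPT)$. Theorem~\ref{thm:main} holds for all pairs \eqref{eq:signal} simultaneously. So the true risk of the selected fit is at most
\[
C_0k_j(\OPT+\omega)+\OPT+\eps/2+\omega ,
\]
where $\omega$ is computed with the largest sparsity used. Taking $n$ so large that $(C_0\max_jk_j+1)\,\omega\le\eps/2$ proves \eqref{eq:risk}.

Part (b) is proved in the same way, using Theorem~\ref{thm:dense}, $R=p^2$ and $s=p$. For (c), scale the sample to have diameter at most one and apply Theorem~\ref{thm:dense} with $k=p$.
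\end{proof}

\end{document}
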